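# Prime points on hypersurfaces via the Cotlar–Stein lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Yamagishi's theorem on the zeros in primes of a form of degree $d$. The proof requires only that the singular locus have codimension at least $6(d-1)2^d+3$, which improves the known conditions for every $d\ge3$. The minor arcs are bounded by one application of the Cotlar–Stein lemma. Unless the form is diagonal, this bound holds for arbitrary weights on the variables and uses nothing about primes.

## 1. Introduction

Let $F\in\mathbb Z[x_1,\dots,x_n]$ be a form of degree $d\ge2$. Put
$$V_F^*=\{x\in\mathbb C^n:\nabla F(x)=0\},\qquad r(F)=n-\dim V_F^*,\qquad B=(d-1)2^d .$$
Birch [1] counted the integer zeros of $F$ when $r(F)>B$; see [7] for a recent improvement. For zeros in primes one assumes the following local conditions.

$(\star)$ $F$ has a non-singular zero in $(0,1)^n$, and a non-singular zero in $(\mathbb Z_p^\times)^n$ for every prime $p$.

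Let $\Lambda$ be the von Mangoldt function and $\Lambda^*$ its restriction to the primes. Yamagishi [15, Theorem 1.1] proved that $(\star)$ implies
$$\sum_{\substack{x\in[1,N]^n\\F(x)=0}}\Lambda^*(x_1)\cdots\Lambda^*(x_n)\gg N^{n-d}\tag{1}$$
for large $N$, provided that $r(F)\ge 2^83^45^2d^3(2d-1)^24^d$. He deduced this from a smoothly weighted asymptotic formula [15, Theorem 2.2], and later weakened the hypothesis in [16]. The first general result, due to Cook and Magyar [3], required $r(F)$ to exceed a tower of exponentials in $d$.

The best previous results are as follows.

* Liu and Zhao [13] obtained an asymptotic formula for non-singular $F$ with $n\ge16d^24^d$. As recorded in [8], their method applies whenever
$$r(F)\ge12d(d-1)4^d+7(d-1)2^d+4d+8.$$
* Diao and Yamagishi [8] treated non-singular $F$ with $d\ge4$ and $n\ge24d^42^d$.
* For $d=2$, the results of Liu [12], Zhao [17] and Green [9] need fewer variables than any general method, including ours.

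The papers [3] and [13] also treat systems of forms, which we do not consider.

### Results

By a *weight* we mean a function $w(t)=w_1(t_1)\cdots w_n(t_n)$, where each $w_i\ge0$ agrees with a function in $C^1(\mathbb R)$ on an interval $J_i\subseteq[0,1]$ and vanishes outside $J_i$.

**Theorem 1.** *Suppose that $r(F)\ge6(d-1)2^d+3$. Let $w$ be a weight and let $\lambda\in\{\Lambda,\Lambda^*\}$. For every $A>0$,*
$$\sum_{\substack{x\in\mathbb N^n\\F(x)=0}}w(x/N)\,\lambda(x_1)\cdots\lambda(x_n)=\mathfrak S\,\mathfrak J(w)\,N^{n-d}+O\big(N^{n-d}(\log N)^{-A}\big),$$
*where $\mathfrak S$ and $\mathfrak J(w)$ are defined in (9). We have $\mathfrak S>0$ if $F$ has a non-singular zero in $(\mathbb Z_p^\times)^n$ for every $p$. We have $\mathfrak J(w)>0$ if $w$ is positive on a neighbourhood of a non-singular real zero of $F$.*

This contains both of Yamagishi's theorems (see §6). For cubic forms it requires $r(F)\ge99$, in place of $4740$.

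The new ingredient is the next theorem. Write $\mathbb T=\mathbb R/\mathbb Z$, $e(t)=e^{2\pi it}$ and $[N]=\mathbb Z\cap[1,N]$. Let $\|t\|_{\mathbb T}$ be the distance from $t$ to $\mathbb Z$. For $N\ge2$ put $L=\log N$, and define the *height* of $\alpha\in\mathbb T$ by
$$H(\alpha)=H_N(\alpha)=\min_{q\in\mathbb N}\max\big(q,\;N^d\|q\alpha\|_{\mathbb T}\big).$$
Thus $\{H>Q\}$ is the usual set of minor arcs with parameter $Q$. Call $F$ *diagonal* if $F=\sum c_ix_i^d$.

**Theorem 2.** *Suppose that $F$ is not diagonal and $r(F)\ge6B+3$. Put $\eta=1/(16B^2)$. For all $Q\ge1$ and all functions $a_1,\dots,a_n:[N]\to\mathbb C$ with $|a_i|\le1$,*
$$\int_{H(\alpha)>Q}\Big|\sum_{x\in[N]^n}a_1(x_1)\cdots a_n(x_n)\,e(\alpha F(x))\Big|\,d\alpha\ \ll_F\ N^{n-d}L^nQ^{-\eta}.$$

### Comparison with earlier proofs

Yamagishi's proof uses Vaughan's identity in every variable and bihomogeneous Weyl differencing. Its major arcs are so large that it also needs zero-density estimates and a separate paper on oscillatory integrals.

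Liu and Zhao avoid the large major arcs. They split the variables into three blocks and prove a mean value estimate with an auxiliary parameter. That estimate deteriorates as the set of integration grows. The loss must be recovered, on each dyadic range of heights, from a power saving for exponential sums over primes with general polynomial phases in the third block. Diao and Yamagishi keep this framework, and add Vinogradov's mean value theorem and Yamagishi's major arcs.

We split the variables into two blocks $y,z$ and regard $e(\alpha F(y,z))$ as a matrix. These matrices are almost orthogonal as $\alpha$ varies, so the Cotlar–Stein lemma integrates them over all the minor arcs at once, losing only logarithms. Any pointwise power saving, however weak, is then enough, and a single monomial involving both $y$ and $z$ supplies one. This removes the third block, the sums over primes with general phases, and the balancing of parameters. The remaining diagonal case is classical.

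Several ideas are borrowed. The decomposition $F=f(y)+g(y,z)$, and the use of Birch's estimate at a difference $\alpha-\beta$ of two frequencies, come from [13, §§4–5]. Removing the weights by means of mixed terms appears in [11], [12] and [15, §4]. The almost orthogonality lemma is due to Cotlar [4] and Stein [14, Chapter VII], and its integral form to Calderón and Vaillancourt [2].

## 2. Classical tools

Implied constants may depend on the forms involved, on $w$, and on fixed exponents such as $A$ and $D$. A *box* is a product of intervals.

We quote two facts about primes.

**Siegel–Walfisz** [6, §22]. *For every $D>0$ there is $c>0$ such that, for $\lambda\in\{\Lambda,\Lambda^*\}$, all $q\le L^D$, all integers $b$ and all intervals $J\subseteq[0,N]$,*
$$\sum_{x\in J,\ x\equiv b\ (\mathrm{mod}\ q)}\lambda(x)=1_{(b,q)=1}\frac{|J|}{\phi(q)}+O\big(Ne^{-c\sqrt L}\big).$$

**Vinogradov–Hua** [10, Theorem 10]. *For every $A>0$ there is $\sigma=\sigma(A,d)$ such that*
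$$\sum_{p\le P}e(ap^d/q)\ll P(\log P)^{-A}$$
*whenever $(a,q)=1$ and $(\log P)^\sigma<q\le P^d(\log P)^{-\sigma}$.*

The second fact is used only when $F$ is diagonal.

For each $q$, the set where $\|q\alpha\|_{\mathbb T}\le QN^{-d}$ has measure at most $2QN^{-d}$. Hence $\{H\le Q\}$ has measure at most $2Q^2N^{-d}$. Since $H\ge1$, it follows that
$$\int_{\mathbb T}H(\alpha)^{-s}\,d\alpha\ll_s N^{-d}\qquad(s>2).\tag{2}$$

Our last tool is Birch's form of Weyl's inequality, which concerns unweighted sums over integers.

**Lemma 3** (Birch [1, §§2–3]; see also [13, §3]). *Let $G\in\mathbb Z[x_1,\dots,x_k]$ be a form of degree $d$. Uniformly in $\alpha$, in real polynomials $P$ of degree less than $d$, and in boxes $\mathcal B\subseteq(0,N]^k$,*
$$N^{-k}\Big|\sum_{x\in\mathcal B\cap\mathbb Z^k}e\big(\alpha G(x)+P(x)\big)\Big|\ll_G L^kH(\alpha)^{-2r(G)/B}.$$

*Proof.* We recall the standard deduction, to make the uniformity visible. Call the left side $\Sigma$. For $h=(h_1,\dots,h_{d-1})\in(\mathbb Z^k)^{d-1}$, define the integral multilinear forms
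$$\Gamma_j(h)=(h_1\cdot\nabla)\cdots(h_{d-1}\cdot\nabla)\,\partial_jG\qquad(1\le j\le k).$$
Let $M(X)$ count the $h$ with $|h|_\infty<X$ and $\|\alpha\Gamma_j(h)\|_{\mathbb T}<X^{d-1}N^{-d}$ for all $j$.

After $d-1$ Weyl differencings the range of summation is still a box. The phase becomes $\alpha\sum_jx_j\Gamma_j(h)$ plus a constant, whatever $P$ is. The resulting Weyl inequality, followed by Davenport's shrinking lemma, gives
$$\Sigma^{2^{d-1}}\ll L^k\frac{M(N)}{N^{(d-1)k}}\ll L^k\frac{M(X)}{X^{(d-1)k}}\qquad(1\le X\le N);$$
see [1, §2] and [5, Chapters 12–13].

Take $X^{d-1}=cH(\alpha)$, where $c=c(G)\in(0,1)$ is small. Dirichlet's theorem gives $H(\alpha)\le N^{d/2}$, so $X\le N$. If $X<1$, the lemma is trivial. Otherwise, let $h$ be counted by $M(X)$. Then $q=|\Gamma_j(h)|$ satisfies $\max(q,N^d\|q\alpha\|_{\mathbb T})<H(\alpha)$, which forces $q=0$.

So $h$ lies on the cone $\Gamma_1=\dots=\Gamma_k=0$. This cone meets the subspace $h_1=\dots=h_{d-1}$ in a copy of $V_G^*$, and therefore has codimension at least $r(G)$. The trivial bound for integer points on a variety gives $M(X)\ll X^{(d-1)k-r(G)}$, and the lemma follows. ∎

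## 3. Proof of Theorem 2

**Lemma 4.** *Let $F$ be as in Theorem 2. The variables can be split as $x=(y,z)$ so that some monomial of $F$ involves both $y$ and $z$, and the forms $f(y)=F(y,0)$ and $g(y,z)=F(y,z)-f(y)$ satisfy*
$$r(f)\ge2B+1,\qquad r(g)\ge4B+1.$$

*Proof.* Adding unused variables does not change $r$. For forms of degree $d$ we have
$$r(G_1+G_2)\le r(G_1)+r(G_2),$$
because $V^*_{G_1+G_2}\supseteq V^*_{G_1}\cap V^*_{G_2}$ and codimension is subadditive for intersections of cones. Also $r(x_iR)\le2$ for any form $R$ of degree $d-1$, since $\nabla(x_iR)$ vanishes where $x_i=R=0$.

As $F$ is not diagonal, we can order the variables so that some monomial involves both $x_1$ and $x_n$. Put $f_m=F(x_1,\dots,x_m,0,\dots,0)$. Then $r(f_0)=0$. Since $x_m$ divides $f_m-f_{m-1}$, we have $r(f_m)\le r(f_{m-1})+2$.

Take the least $m$ with $r(f_m)\ge2B+1$, and let $y=(x_1,\dots,x_m)$. Then $r(f)\le2B+2$, so $r(g)\ge r(F)-r(f)\ge4B+1$. In particular $1\le m<n$, so $x_1$ belongs to $y$ and $x_n$ to $z$. ∎

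Below, $\|\cdot\|$ denotes the operator norm.

**Lemma 5** (Cotlar–Stein). *Let $E\subseteq\mathbb T$ be measurable. Let $(T_\alpha)_{\alpha\in E}$ be a measurable family of linear maps between two finite-dimensional Hilbert spaces, with $\|T_\alpha\|\le1$. Suppose that $\kappa\ge0$ is integrable on $\mathbb T$ and that*
$$\max\big(\|T_\alpha^*T_\beta\|,\ \|T_\alpha T_\beta^*\|\big)\le\kappa(\alpha-\beta)^2\qquad(\alpha,\beta\in E).$$
*Then $T=\int_ET_\alpha\,d\alpha$ satisfies $\|T\|\le\int_{\mathbb T}\kappa$.*

*Proof.* We have
$$\|T\|^{2k}=\|(T^*T)^k\|\le\int_{E^{2k}}\|T_{\alpha_1}^*T_{\alpha_2}\cdots T_{\alpha_{2k-1}}^*T_{\alpha_{2k}}\|\,d\alpha_1\cdots d\alpha_{2k}.$$
Bound the integrand in two ways. First pair the factors as $(1,2),(3,4),\dots$. Then pair them as $(2,3),(4,5),\dots$, bounding the two end factors by $1$. The geometric mean of the two bounds is $\prod_{j=1}^{2k-1}\kappa(\alpha_j-\alpha_{j+1})$. Hence $\|T\|^{2k}\le(\int_{\mathbb T}\kappa)^{2k-1}$. Take $2k$-th roots and let $k\to\infty$. ∎

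*Proof of Theorem 2.* Split the variables as in Lemma 4, with $y\in Y=[N]^m$ and $z\in Z=[N]^{n-m}$. Give $Y$ and $Z$ the uniform probability measures, and write $\mathbb E$ for averages. Define $T_\alpha:L^2(Z)\to L^2(Y)$ by
$$(T_\alpha v)(y)=\mathbb E_z\,e(\alpha F(y,z))\,v(z).$$
By Cauchy–Schwarz, an operator with kernel $K$ has norm at most $(\mathbb E|K|^2)^{1/2}$. In particular $\|T_\alpha\|\le1$. Put $\varepsilon=1/(2B)$. We apply Lemma 3 three times.

**(a)** The kernel of $T_\alpha^*T_\beta$ at $(z,z')$ is $\mathbb E_y\,e\big(\beta F(y,z')-\alpha F(y,z)\big)$. As a polynomial in $y$, the phase is $(\beta-\alpha)f(y)$ plus terms of degree less than $d$. Since $r(f)\ge2B+1$,
$$\|T_\alpha^*T_\beta\|\ll L^nH(\alpha-\beta)^{-4-4\varepsilon}.\tag{3}$$

**(b)** The kernel of $T_\alpha T_\beta^*$ at $(y,y')$ is $\mathbb E_z\,e\big(\alpha F(y,z)-\beta F(y',z)\big)$. Hence
$$\|T_\alpha T_\beta^*\|^2\le\mathbb E_{y,y',z,z'}\,e\big(\alpha F(y,z)-\alpha F(y,z')-\beta F(y',z)+\beta F(y',z')\big).\tag{4}$$
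Write $y'=y+s$, and fix one of the $O(N^n)$ pairs $(s,z')$. Then $(y,z)$ runs over a box. The part of the phase of degree $d$ in $(y,z)$ is
$$\alpha F(y,z)-\alpha f(y)-\beta F(y,z)+\beta f(y)=(\alpha-\beta)\,g(y,z).$$
Since $r(g)\ge4B+1$,
$$\|T_\alpha T_\beta^*\|^2\ll L^nH(\alpha-\beta)^{-8-4\varepsilon}.\tag{5}$$

**(c)** When $\beta=\alpha$, the phase in (4) is $\alpha\Delta$, where
$$\Delta=F(y,z)-F(y,z')-F(y',z)+F(y',z')$$
is a form of degree $d$ in $2n$ variables. Setting $y'=0$ and $z'=0$ leaves exactly the monomials of $F$ that involve both $y$ and $z$. So $\Delta\ne0$, and therefore $r(\Delta)\ge1$. This gives
$$\|T_\alpha\|^4=\|T_\alpha T_\alpha^*\|^2\ll L^{2n}H(\alpha)^{-4\varepsilon}.\tag{6}$$

Now let $E=\{H>Q\}$. By (6), $\|T_\alpha\|\|T_\beta\|\ll L^nQ^{-2\varepsilon}$ for $\alpha,\beta\in E$. Together with (3) and (5), this shows that the hypothesis of Lemma 5 holds with
$$\kappa(\gamma)=CL^n\min\big(Q^{-\varepsilon},\,H(\gamma)^{-2-\varepsilon}\big)$$
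for some $C=C(F)$. We have $\min(s,t)\le s^{\varepsilon/4}t^{1-\varepsilon/4}$ and $(2+\varepsilon)(1-\varepsilon/4)>2$. So (2) gives
$$\int_{\mathbb T}\kappa\ll L^nQ^{-\varepsilon^2/4}N^{-d}=L^nQ^{-\eta}N^{-d}.$$

Let $S(\alpha)$ be the sum in Theorem 2. Write $a_1(x_1)\cdots a_n(x_n)=u(y)v(z)$, where $|u|,|v|\le1$. Choose a measurable function $\theta$ with $|\theta|=1$ and $\theta S=|S|$. The family $\theta(\alpha)T_\alpha$ satisfies the hypothesis of Lemma 5 with the same $\kappa$. With $T=\int_E\theta(\alpha)T_\alpha\,d\alpha$, we conclude that
$$\int_E|S(\alpha)|\,d\alpha=\lfloor N\rfloor^n\,\mathbb E_y\,u(y)(Tv)(y)\le N^n\|T\|\ll N^{n-d}L^nQ^{-\eta}.\qquad∎$$

## 4. Proof of Theorem 1: the minor arcs

The rest of the argument is standard. From now on let
$$S(\alpha)=\sum_{x\in[N]^n}w(x/N)\,\lambda(x_1)\cdots\lambda(x_n)\,e(\alpha F(x)),$$
so that the sum in Theorem 1 equals $\int_{\mathbb T}S$. Let $Q=L^D$, where $D\ge A$ is large in terms of $A$, $n$ and $d$, and let $N$ be large.

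Let $\mathfrak M\subset\mathbb T$ be the union of the disjoint arcs
$$\{a/q+\gamma N^{-d}:|\gamma|\le Q\},\qquad1\le a\le q\le Q,\quad(a,q)=1.$$
Its complement $\mathfrak m$ lies in $\{H>Q\}$. We claim that
$$\int_{\mathfrak m}|S(\alpha)|\,d\alpha\ll N^{n-d}L^{-A}.\tag{7}$$

**Non-diagonal forms.** Since $w_i(x/N)\lambda(x)\ll L$, Theorem 2 bounds the integral by $O(N^{n-d}L^{2n-\eta D})$. This proves (7).

**Diagonal forms.** Here $r(F)$ is the number of non-zero coefficients. After reordering the variables we may write
$$F=cx_1^d+G_1(y)+G_2(z),\qquad c\ne0,\quad r(G_1),r(G_2)>B.$$
Correspondingly $S=S_0S_1S_2$. Let $k_j$ be the number of variables of $G_j$. By orthogonality, Lemma 3 and (2),
$$\int_{\mathbb T}|S_j|^2\ll L^{2k_j}\int_{\mathbb T}\Big|\sum_{x\in[N]^{k_j}}e(\alpha G_j(x))\Big|^2d\alpha\ll L^{4k_j}N^{2k_j-d}\qquad(j=1,2).$$
Hence $\int_{\mathbb T}|S_1S_2|\ll L^{2n}N^{n-1-d}$.

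Let $\alpha\in\mathfrak m$. By Dirichlet's theorem, $c\alpha=a/q+\beta$ with
$$(a,q)=1,\qquad q\le|c|N^d/Q,\qquad|q\beta|\le Q/(|c|N^d).$$
Since $H(\alpha)>Q$, we must have $|c|q>Q$, and so $|\beta|\le N^{-d}$. Removing the higher prime powers and summing by parts, we get
$$S_0(\alpha)\ll N^{1/2}L+L\max_{P\le N}\Big|\sum_{p\le P}e(ap^d/q)\Big|.$$
Put $A'=A+2n+1$. The inner sum is $O(NL^{-A'})$. This is trivial for $P\le NL^{-A'}$. For larger $P$ it follows from the Vinogradov–Hua estimate, provided $D>\sigma(A',d)+dA'$. Thus $S_0\ll NL^{-A-2n}$ on $\mathfrak m$, and (7) follows.

## 5. Proof of Theorem 1: the major arcs

For $(a,q)=1$ and $\gamma\in\mathbb R$, put
$$C(q,a)=\phi(q)^{-n}\sum_{b\in((\mathbb Z/q\mathbb Z)^\times)^n}e(aF(b)/q),\qquad I(\gamma)=\int_{\mathbb R^n}w(t)\,e(\gamma F(t))\,dt.$$

### Convergence

We first show that
$$C(q,a)\ll q^{-3},\qquad I(\gamma)\ll(1+|\gamma|)^{-2}.\tag{8}$$
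Both bounds come from Lemma 3, in which the exponent $2r(F)/B$ exceeds $12$. We may assume that $q\ge2$ and $|\gamma|\ge2$.

The identity
$$1_{(b,q)=1}=\sum_{\ell\mid q}\frac{\mu(\ell)}{\ell}\sum_{j=1}^{\ell}e(jb/\ell)$$
writes the coprimality condition as a combination of linear phases. The absolute values of the coefficients sum to at most $\tau(q)$, the number of divisors of $q$. Insert this identity in each variable. We have $H_q(a/q)\ge q$, since $\|q'a/q\|_{\mathbb T}\ge1/q$ for $1\le q'<q$. Lemma 3, with $q$ in place of $N$, therefore gives
$$C(q,a)\ll\Big(\frac{q\,\tau(q)\log q}{\phi(q)}\Big)^nq^{-12}\ll q^{-3}.$$

Next put $R=|\gamma|^3$ and $\alpha=\gamma R^{-d}$. Then $H_R(\alpha)\ge|\gamma|$, since $R^d\|q\alpha\|_{\mathbb T}=q|\gamma|$ for $1\le q<|\gamma|$. Uniformly in boxes $\mathcal B\subseteq(0,1]^n$, Lemma 3 with $R$ in place of $N$ gives
$$\int_{\mathcal B}e(\gamma F(t))\,dt=R^{-n}\sum_{x\in R\mathcal B\cap\mathbb Z^n}e(\alpha F(x))+O(|\gamma|/R)\ll|\gamma|^{-2}.$$
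Integration by parts in each variable inserts the weight $w$. This proves (8).

Let $\rho(q)$ be the sum of $C(q,a)$ over the reduced residues $a$ modulo $q$. By (8), the expressions
$$\mathfrak S=\sum_{q=1}^\infty\rho(q),\qquad\mathfrak J(w)=\int_{\mathbb R}I(\gamma)\,d\gamma\tag{9}$$
converge absolutely. Truncating them to $q\le Q$ and $|\gamma|\le Q$ changes each by $O(1/Q)$.

### The asymptotic formula

Let $q\le Q$, $(a,q)=1$ and $|\gamma|\le Q$. Cut $J_1\times\dots\times J_n$ into $\lceil Q^5\rceil^n$ boxes $\mathcal C$ of equal size. On each of them, $w(t)e(\gamma F(t))$ is constant up to an error $O(Q^{-4})$. Splitting into residue classes modulo $q$ and applying Siegel–Walfisz in each variable gives
$$\sum_{x\in N\mathcal C\cap\mathbb N^n}\lambda(x_1)\cdots\lambda(x_n)\,e(aF(x)/q)=C(q,a)N^n\operatorname{vol}(\mathcal C)+O\big(q^nN^ne^{-c\sqrt L}\big).$$
Summing over the boxes, and using $\sum_{x\le N}\lambda(x)\ll N$, we obtain
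$$S(a/q+\gamma N^{-d})=N^n\big(C(q,a)I(\gamma)+O(Q^{-4})\big).$$
The measure of $\mathfrak M$ is at most $2Q^3N^{-d}$. Therefore
$$\int_{\mathfrak M}S(\alpha)\,d\alpha=N^{n-d}\big(\mathfrak S\,\mathfrak J(w)+O(1/Q)\big).$$
Together with (7), this proves the formula in Theorem 1.

### Positivity of $\mathfrak S$

By the Chinese remainder theorem, $\rho$ is multiplicative. So $\mathfrak S=\prod_p\sigma_p$, where $\sigma_p=\sum_{j\ge0}\rho(p^j)=1+O(p^{-2})$. It suffices to show that each $\sigma_p$ is positive. By orthogonality,
$$\sum_{j=0}^k\rho(p^j)=\frac{p^k}{\phi(p^k)^n}\,\#\{b\in((\mathbb Z/p^k\mathbb Z)^\times)^n:F(b)\equiv0\ (\mathrm{mod}\ p^k)\}.$$

Let $\xi\in(\mathbb Z_p^\times)^n$ be a non-singular zero of $F$. Say that $\partial_1F(\xi)$ has valuation $\nu<\infty$. By Hensel's lemma, every $(b_2,\dots,b_n)$ congruent to $(\xi_2,\dots,\xi_n)$ modulo $p^{2\nu+1}$ extends to a zero of $F$ in $(\mathbb Z_p^\times)^n$. For $k>2\nu$, the count above is thus at least $p^{(k-2\nu-1)(n-1)}$. Hence $\sigma_p\ge p^{-(2\nu+1)(n-1)}>0$.

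### Positivity of $\mathfrak J(w)$

By dominated convergence and Fubini's theorem,
$$\mathfrak J(w)=\lim_{R\to\infty}\int_{-R}^R\Big(1-\frac{|\gamma|}R\Big)I(\gamma)\,d\gamma=\lim_{R\to\infty}\int_{\mathbb R^n}w(t)\,R\Big(\frac{\sin\pi RF(t)}{\pi RF(t)}\Big)^2dt.$$
The last integrand is non-negative. Let $U$ be a small neighbourhood of a non-singular zero, on which $w\gg1$ and $F$ is one of a system of local coordinates. The set $\{t\in U:|F(t)|\le1/(2R)\}$ has measure $\gg1/R$, and the integrand is $\gg R$ on it. Hence $\mathfrak J(w)>0$.

This completes the proof of Theorem 1. ∎

## 6. Deduction of Yamagishi's theorems

Assume $(\star)$ and $r(F)\ge2^83^45^2d^3(2d-1)^24^d$. Then $r(F)\ge6B+3$. Theorem 1 with $\lambda=\Lambda^*$ and $w=1_{[0,1]^n}$ gives (1), which is [15, Theorem 1.1].

The statement [15, Theorem 2.2] is the formula of Theorem 1, with a positive leading constant, for $\lambda=\Lambda$ and $w_i(t)=\omega(t-x_{0,i})$. Here $x_0\in(0,1)^n$ is a non-singular zero, $\delta>0$ is small, and $\omega\ge0$ is smooth with
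$$[-\delta/2,\delta/2]\subseteq\operatorname{supp}\omega\subseteq[-\delta,\delta].$$
We need only find a non-singular zero at which $w>0$. If $\omega(0)>0$, we take $x_0$.

In general, let $\mathcal Z$ be the non-empty $(n-1)$-dimensional manifold of non-singular real zeros $t$ with $|t-x_0|_\infty<\delta/2$. No coordinate $t_i$ is constant on a non-empty open subset of $\mathcal Z$. Otherwise $F$ would vanish on a hyperplane $t_i=c\ne0$, and hence identically, by homogeneity. Since $\{\omega>0\}$ is dense in $\operatorname{supp}\omega$, each of the $n$ sets $\{t\in\mathcal Z:w_i(t_i)>0\}$ is open and dense in $\mathcal Z$. Any point of their intersection is a zero of the required kind. ∎
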